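\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Xc}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title{Reflections of nilpotent groups need not be nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Galois theory of central extensions is built on reflections whose units are quotient maps. For an arbitrary reflection of the category of groups, E.~Dror Farjoun asked whether nilpotency is still preserved, and whether the reflection of a finite $p$-group is still one of its quotients. We answer both questions in the negative. For every prime $p$ and every $c\geq 3$, we give a finite $p$-group of class $c$ with reflections of every infinite cardinality, all containing non-abelian free groups. Since class $2$ is known to be preserved, the bound on $c$ is exact. It follows that a homotopical localisation of a nilpotent space need not be nilpotent.
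\end{abstract}

\maketitle

\section{Introduction}

A \emph{reflection} of a category $\Cc$ is given by a full replete subcategory $\Xc$ and a left adjoint $I\colon\Cc\to\Xc$ of its inclusion. We write $\eta_A\colon A\to I(A)$ for the unit. Reflections are the basic data of categorical Galois theory. If $\Cc$ is exact Mal'tsev and $\Xc$ is closed under subobjects and regular quotients, then $I$ determines a notion of central extension \cite{JK}, and T.~Everaert \cite{Everaert} proved that it determines $n$-fold central extensions for every $n$. The model case is the abelianisation of groups, which gives back the usual central extensions. Finite towers of these over the trivial group are the nilpotent groups, and the same recipe defines nilpotent objects in exact Mal'tsev categories \cite{BB}.

The reflections of this theory have one feature in common, which is part of condition (B) in \cite{Everaert}: their units are extensions. Thus $I(A)$ is a quotient of $A$, and it is nilpotent whenever $A$ is. Many important reflections of the category of groups are not of this kind, for instance localisation at a set of primes and Bousfield's homology localisations. These examples preserve nilpotency nevertheless. If arbitrary reflections are to be related to the theory of central extensions, one needs to know whether this is a general fact.

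The question can be put without mentioning subcategories. A homomorphism $\eta\colon G\to H$ is called a \emph{localisation} if composition with $\eta$ is a bijection
\[
\Hom(H,H)\longrightarrow\Hom(G,H).
\]
Every reflection unit is a localisation. Conversely, given a localisation $\eta$, the groups $X$ for which $\Hom(H,X)\to\Hom(G,X)$ is bijective form a reflective subcategory \cite[Theorem~1.39]{AR}, and $\eta$ is its unit at $G$. The following two problems are due to E.~Dror Farjoun; see \cite{AIP,Aschbacher,Casacuberta,Libman}.
\begin{itemize}
\item[(F1)] If $G\to H$ is a localisation and $G$ is nilpotent, is $H$ nilpotent?
\item[(F2)] Is every localisation of a finite $p$-group surjective?
\end{itemize}

The evidence so far has been positive. Localisations preserve abelian groups and, by an argument of Dwyer and Farjoun, nilpotent groups of class at most $2$ \cite{Casacuberta,Libman}. Aschbacher \cite{Aschbacher} obtained further positive results, some of them in class $3$ (see Remark~\ref{finalremark}). Akhtiamov, Ivanov and Pavutnitskiy \cite{AIP} answered both questions affirmatively for right exact reflections. The dual of (F1), for cellular covers, holds without restriction \cite{FGS}. Finite groups with infinite localisations are known, and finite non-abelian simple groups even have arbitrarily large ones \cite{GRS,GS,Prz}, but these constructions do not apply to nilpotent groups. For the link between localisations and admissible Galois structures, see \cite{GranScherer}.

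In this article we show that the answer to both (F1) and (F2) is no. We know of no earlier counterexample to either. For an odd prime $p$, one counterexample is
\[
G=\ker\bigl(\SL_2(\Z/p^4)\to\SL_2(\Z/p)\bigr),
\]
a group of order $p^9$ and class $3$. It has localisations of every infinite cardinality which contain non-abelian free groups, and one of them is finitely presented. There are such examples for all primes and all classes $c\geq3$ (Theorem~\ref{maintheorem}). They come from a general criterion (Theorem~\ref{criterion}): \emph{a finite group has arbitrarily large localisations as soon as some non-central element is killed by all of its non-injective endomorphisms.}

To prove the criterion, we adjoin to $G$ solutions of long equations which have no solution in $G$. We do so symmetrically under $\Aut(G)$, so that all automorphisms extend, and we use small cancellation theory to show that each system of equations has just one solution. A reflection is known to preserve central elements, so the centre of $G$ has to remain central. We therefore work over an amalgamated product, and the uniqueness of solutions is finally detected inside the amalgamated subgroup. The use of small cancellation and torsion generators to control endomorphisms goes back to Miller and Schupp \cite{MS}. Rigid graphs were used to produce large localisations by Prze\'zdziecki \cite{Prz}.

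Finally, we recall that Farjoun's questions originate in homotopy theory, where they are test cases for the behaviour of nilpotent spaces under the localisation functors $L_f$ of \cite{Farjoun}. Our examples show that these functors do not preserve nilpotent spaces, even when the space is the classifying space of a finite $p$-group (Corollary~\ref{spaces}).

\section{Existence of large localisations}

\emph{In this section $G$ is a finite group, and $D$ is the intersection of the kernels of its non-injective endomorphisms. We assume that $D$ is not contained in the centre of $G$. We also fix a non-empty set $V$.}
\medskip

The subgroup $D$ is characteristic, hence so is its centraliser $C$. Our assumption says that $\bar G=G/C$ is non-trivial. Choose $g_0\in G\setminus C$, and let $d_1,\dots,d_k$ be the non-identity elements of $D\setminus g_0C$. These generate $D$. Indeed, if $D$ is abelian, it is contained in $C$. Otherwise its centre $D\cap C$ has index at least $4$, so that $g_0C$ contains at most a quarter of $D$.

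Let $\Omega\subseteq\bar G\times D^k$ be the orbit of $(\bar g_0,d_1,\dots,d_k)$ under $\Aut(G)$, and write its elements as
\[
\omega=(\bar g_\omega,d_{\omega,1},\dots,d_{\omega,k}).
\]
Then $\bar g_\omega\neq1$, and the $d_{\omega,i}$ are non-identity generators of $D$ whose images in $\bar G$ differ from $\bar g_\omega$. The group $G$ acts on $\Omega$ by conjugation, and \emph{the stabiliser of every point is exactly $C$}. We choose a set $\Omega_0$ of representatives for the $G$-orbits.

By a theorem of Vop\v enka, Pultr and Hedrl\'in \cite{VPH}, there is a relation $E\subseteq V\times V$ such that the identity is the only map $f\colon V\to V$ with $(f\times f)(E)\subseteq E$. We fix such an $E$ containing no pair $(v,v)$. This is automatic if $|V|\geq2$, and we take $E=\emptyset$ if $|V|=1$.

Next we choose the equations. Let $b$ be a positive multiple of $2|G|$, large enough that
\[
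b^2\geq100m,\qquad\text{where } m=3\bigl((k+2)b+1\bigr).
\]
For $0\leq i\leq k$, put
\[
w_i(x,y)=\prod_{a=(i+1)b+1}^{(i+2)b}(xy)^a\,xy^2 ,
\]
with the factors in order of increasing $a$. The number $n_i$ of occurrences of $x$ in $w_i$ is a multiple of $b/2$, hence of $|G|$, and $n_i\geq100m$. The exponents of $y$ form a cyclic sequence of runs of $1$'s, separated by single $2$'s. We shall use three properties of these sequences:
\begin{itemize}
\item each has at least three runs;
\item no run length occurs twice in the whole family $w_0,\dots,w_k$;
\item any $m$ cyclically consecutive exponents include three $2$'s, and hence two complete consecutive runs.
\end{itemize}
Choose a prime $\ell$ larger than $|G|$ and than every $3n_i$. Then $\ell$ divides neither the exponent sum of $y$ in $w_i$ nor the total exponent sum of $w_i$.

We define $H$ to be the group obtained from $G$ by adjoining generators $t_{\omega,v}$, for $\omega\in\Omega$ and $v\in V$, subject to the relations
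\begin{itemize}
\item[(R1)] $t_{\omega,v}^{\ell}=1$;
\item[(R2)] $x\,t_{\omega,v}\,x^{-1}=t_{x\cdot\omega,v}$ for $x\in G$;
\item[(R3)] $w_i(g,t_{\omega,v})=d_{\omega,i}$ for $1\leq i\leq k$ and $g\in G$ with image $\bar g_\omega$;
\item[(R4)] $w_0(t_{\omega,v},t_{\omega,v'})=1$ for $(v,v')\in E$.
\end{itemize}
Our goal is to prove that $G\to H$ is a localisation.

Let $F$ be the group obtained by imposing (R1) and (R2) only, and put
\[
T=\{t_{\omega,v}\mid\omega\in\Omega_0,\ v\in V\}.
\]
The relations (R2) express the other generators in terms of $G$ and $T$, and say that $C$ centralises $T$. So $F$ is the free product of $G$ and the groups $C\times\langle t\rangle$, $t\in T$, amalgamated along $C$. The subgroup $C$ is normal in $F$, and $\bar F=F/C$ is the free product of $\bar G$ and the groups $\langle t\rangle$ of order $\ell$. We call the latter the \emph{cyclic factors} of $\bar F$; this term never refers to $\bar G$. Bars denote images modulo $C$, and are omitted on the elements of $T$.

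There is a retraction $\rho\colon F\to G$ sending every $t_{\omega,v}$ to $1$. The element $w_i(g,t_{\omega,v})$ of $F$ depends on $g$ only through $\bar g$. Indeed, changing $g$ within its coset multiplies this element by an element of $C$, whereas its image under $\rho$ is always $g^{n_i}=1$. Moreover, the relations (R3) and (R4) for $x\cdot\omega$ are conjugates of those for $\omega$. Hence $H=F/N$, where $N$ is the normal closure of the \emph{relators}
\[
d_{\omega,i}^{-1}\,w_i(g,t_{\omega,v})\qquad\text{and}\qquad w_0(t_{\omega,v},t_{\omega,v'})
\]
from (R3) and (R4) with $\omega\in\Omega_0$. We write $\bar H=\bar F/\bar N$.

A \emph{letter} is a non-trivial element of a factor of $\bar F$. We identify the elements of $\bar F$ with their normal forms, which are words in which adjacent letters lie in different factors, and we write $|h|$ for the number of letters of $h$. A \emph{string} of a word is a sequence of consecutive letters.

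Let $0\leq i\leq k$, let $t\in T$, let $x$ be a letter outside $\langle t\rangle$, and let $u$ be a non-zero residue modulo $\ell$. A \emph{test word of type $(i,x,t,u)$} is a word obtained from $w_i(x,t^u)$ by replacing its first letter with any letter of the same factor. Strings of test words and of their inverses will be read cyclically. For every relator $r$, the word $\bar r$ is a test word with $u=1$, and $|\bar r|\geq200m$. Different relators have different types.

\begin{lemma}\label{matching}
Suppose that a test word $W$ has a string of $2m$ letters in common with $\bar r^{\,\epsilon}$, where $r$ is a relator and $\epsilon=\pm1$. Then $\epsilon=1$, the words $W$ and $\bar r$ have the same type, and the string has the same position in both.
\end{lemma}

\begin{proof}
Let $W$ have type $(i,x,t,u)$, and let $\bar r$ have type $(i',x',t',1)$. The string contains $m$ letters from $\langle t\rangle$, and these take each of the values $t^u$ and $t^{2u}$ at least twice. The letters of $\bar r^{\,\epsilon}$ outside $\langle t'\rangle$ are all equal, with one possible exception. Therefore $t=t'$.

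Among these $m$ letters, the value that occurs twice in succession is $t^u$ when they are read in $W$, and $t^\epsilon$ when they are read in $\bar r^{\,\epsilon}$. So $u=\epsilon$. The string displays two complete consecutive runs, and their lengths show that $i=i'$. There are at least three runs, all of different lengths, so the same two runs cannot also follow each other in the opposite order. Hence $\epsilon=1$, and the position of the string is determined. Finally, all but at most two of the other $m$ letters of the string are equal to both $x$ and $x'$, so $x=x'$.
\end{proof}

This gives the small cancellation condition. We record what we need from it, and postpone the verification to Section~\ref{proofcancellation}.

\begin{lemma}\label{cancellation}
The homomorphism $G\to H$ is injective. Every non-trivial element of $\bar N$ has a string of more than $\frac{9}{10}|\bar r|$ letters in common with $\bar r^{\,\pm1}$, for some relator $r$.
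\end{lemma}

We may thus regard $G$ as a subgroup of $H$, and then $\bar H=H/C$. No non-trivial word of length less than $180m$ lies in $\bar N$. In particular, the factors of $\bar F$ embed in $\bar H$. Also, the elements $t_{\omega,v}$ of $H$ have order $\ell$ and are pairwise distinct, because their images in $\bar F$ are distinct words of length at most $3$.

We shall use two simple observations. A word which contains more than half of some $\bar r^{\,\pm1}$ as a string can be replaced by a shorter word with the same image in $\bar H$. And no $\bar r^{\,\pm1}$ contains a letter from a cyclic factor together with its inverse, since all exponents in $\bar r$ are $1$ or $2$ and $\ell\geq5$.

\begin{lemma}\label{freeproduct}
Let $B$ be a factor of $\bar F$, possibly $\bar G$ itself, and let $h\in\bar H\setminus\bar GB$. Then the homomorphism $\bar G*B\to\bar H$ given by $x\mapsto x$ on $\bar G$ and by $y\mapsto hyh^{-1}$ on $B$ is injective.
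\end{lemma}

\begin{proof}
The assertion depends only on the double coset $\bar GhB$. We may therefore assume that $h$ is represented by a word, also denoted $h$, which is shortest among all words representing elements of this double coset. This word is non-empty, its first letter lies in a cyclic factor, and its last letter is not in $B$.

Suppose that the homomorphism is not injective. Since the factors embed, $\bar N$ then contains a word
\[
x_1\,h\,y_1\,h^{-1}\cdots x_q\,h\,y_q\,h^{-1},
\]
where $q\geq1$ and the $x_j\in\bar G$ and $y_j\in B$ are letters. This word is in normal form. By Lemma~\ref{cancellation}, it has a string $s$ of more than $\frac9{10}|\bar r|$ letters in common with some $\bar r^{\,\pm1}$.

We claim that an $x_j$ or $y_j$ can occur in $s$ only among its first two or last two letters. Indeed, the two neighbours of an inner $x_j$ are mutually inverse letters from a cyclic factor. The same is true of $y_j$, unless the last letter of $h$ lies in $\bar G$. In that case $|h|\geq2$, and it is true of the two letters at distance $2$ from $y_j$. As $s$ contains no such pair of letters, the claim follows.

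Deleting two letters from each end of $s$ thus leaves a string of $h$ or of $h^{-1}$. Its length exceeds $\frac12|\bar r|$, contrary to the minimality of $h$.
\end{proof}

Taking $B=\bar G$, we see that $\bar G$ is \emph{malnormal} in $\bar H$, that is, $\bar G\cap h\bar Gh^{-1}=1$ for $h\notin\bar G$.

\begin{lemma}\label{torsion}
Every element of order $\ell$ in $H$ is conjugate to a power of an element of $T$. Every finite subgroup of $H$ of order prime to $\ell$ is conjugate to a subgroup of $G$.
\end{lemma}

\begin{proof}
We first show that an element of finite order in $\bar H$ is conjugate into a factor. Let $h$ be a shortest word representing a conjugate of it, and suppose that $|h|\geq2$. The first and last letters of $h$ lie in different factors, so the normal form of $h^q$ consists of $q$ copies of $h$. For a suitable $q\geq1$, this word has a string $s$ of more than $\frac9{10}|\bar r|$ letters in common with some $\bar r^{\,\pm1}$.

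Any $|h|$ or fewer consecutive letters of $h^q$ form a string of a cyclic permutation of $h$. By minimality, we must therefore have $|h|\leq\frac12|\bar r|$. But $s$ has period $|h|$ and $|s|-|h|\geq2m$. So the first $2m$ letters of $s$ occur in $\bar r^{\,\pm1}$ at two different positions, which contradicts Lemma~\ref{matching}.

As $\ell$ does not divide $|G|$, it follows that an element of order $\ell$ in $H$ is conjugate into some $C\times\langle t\rangle$, hence into $\langle t\rangle$.

For the second assertion, let $K$ be the image in $\bar H$ of the given subgroup. It suffices to show that $K$ lies in a conjugate of $\bar G$, so assume that it does not. The non-trivial subgroups of the form $K\cap h\bar Gh^{-1}$ are then proper, and they cover $K$ by the first part of the proof. By malnormality, they are self-normalising in $K$ and any two different ones intersect trivially. The $K$-conjugates of one such subgroup $B$ thus contain exactly $|K|-|K:B|$ non-identity elements. This number lies between $|K|/2$ and $|K|-2$. So one conjugacy class accounts for fewer than the $|K|-1$ non-identity elements of $K$, and two classes account for more. This is a contradiction.
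\end{proof}

We can now solve our equations in $H$, for arbitrary coefficients in $G$.

\begin{lemma}\label{solutions}
Let $1\leq i\leq k$, let $x,d\in G$, and let $y\in H$ be an element of order $\ell$ with $w_i(x,y)=d$. Then $y=t_{\omega,v}$ for some $\omega\in\Omega$ and $v\in V$ such that $\bar x=\bar g_\omega$ and $d=d_{\omega,i}$.
\end{lemma}

\begin{proof}
If $\bar x=1$, then $w_i(\bar x,\bar y)$ has order $\ell$ and cannot equal $\bar d$. So $\bar x\neq1$. By Lemma~\ref{torsion}, we have $y=ht^uh^{-1}$ with $t\in T$, $h\in H$ and $u\not\equiv0\pmod\ell$. The equation $w_i(\bar x,\bar y)=\bar d$ does not hold in the free product $\bar G*\langle\bar y\rangle$. Hence $\bar h\in\bar G\langle t\rangle$ by Lemma~\ref{freeproduct}, and we may take $h\in G$. By (R2), the assertion is invariant under simultaneous conjugation of $x$, $y$ and $d$ by an element of $G$. We may thus assume that $y=t^u$, where $t=t_{\omega,v}\in T$.

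Now $\bar d^{-1}w_i(\bar x,t^u)$ is a non-trivial element of $\bar N$. It differs from the test word $w_i(\bar x,t^u)$ at most by a change or deletion of the first letter. By Lemmas~\ref{cancellation} and~\ref{matching}, some relator has type $(i,\bar x,t,u)$. This means that $u=1$ and $\bar x=\bar g_\omega$. Then (R3) gives $d=w_i(x,t_{\omega,v})=d_{\omega,i}$.
\end{proof}

Putting these lemmas together, we arrive at the criterion announced in the introduction.

\begin{theorem}\label{criterion}
Let $G$ be a finite group with a non-central element that is killed by every non-injective endomorphism of $G$. Then there are injective localisations $G\to H$ such that $H$ contains a non-abelian free group. The group $H$ may be chosen finitely presented, or of any prescribed infinite cardinality.
\end{theorem}

\begin{proof}
Let $H$ be as above, and let $\phi\colon G\to H$ be a homomorphism. We must show that $\phi$ extends uniquely to an endomorphism of $H$. By Lemma~\ref{torsion}, after composing with an inner automorphism of $H$ we may assume that $\phi$ is an endomorphism of $G$.

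Suppose first that $\phi$ is not injective, so that $\phi(D)=1$. Sending every $t_{\omega,v}$ to $1$ defines a homomorphism $H\to G/D$, through which $\phi$ extends. If $\psi$ is any extension of $\phi$ and $y=\psi(t_{\omega,v})$, then (R3) gives
\[
w_1(\phi(g),y)=\phi(d_{\omega,1})=1,
\]
where $g$ is a lift of $\bar g_\omega$. No $d_{\omega',1}$ is equal to $1$, so $y$ cannot have order $\ell$, by Lemma~\ref{solutions}. Hence $y=1$, and the extension is unique.

Suppose next that $\phi$ is an automorphism. The relations (R1)--(R4) are permuted when we apply $\phi$ to the elements of $G$ and send $t_{\omega,v}$ to $t_{\phi\cdot\omega,v}$. So $\phi$ extends to an automorphism of $H$. For uniqueness, it remains to show that an endomorphism $\psi$ of $H$ which is the identity on $G$ is the identity.

Fix $\omega\in\Omega_0$ and a lift $g$ of $\bar g_\omega$. For $v\in V$, the element $y=\psi(t_{\omega,v})$ satisfies
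\[
w_i(g,y)=d_{\omega,i}\qquad(1\leq i\leq k).
\]
Since $w_i(g,1)=1\neq d_{\omega,i}$, it has order $\ell$. By Lemma~\ref{solutions}, $y=t_{\omega',v'}$ for some pair $(\omega',v')$. This pair is determined by $y$, so we may apply the lemma for every $i$ and conclude that $\omega'=\omega$. Thus $\psi(t_{\omega,v})=t_{\omega,f(v)}$ for some map $f\colon V\to V$.

If $(v,v')\in E$, then (R4) gives $w_0(t_{\omega,f(v)},t_{\omega,f(v')})=1$ in $H$. Here $f(v)\neq f(v')$, because $\ell$ does not divide the total exponent sum of $w_0$. The left hand side is therefore a test word in $\bar N$. By Lemmas~\ref{cancellation} and~\ref{matching}, it has the type of a relator, which means that $(f(v),f(v'))\in E$. By the choice of $E$, the map $f$ is the identity. So $\psi$ fixes $G$ and $T$, which generate $H$. This proves that $G\to H$ is a localisation.

For $t\in T$, the element $h=t\bar g_0$ is not in $\bar G\langle t\rangle$, since otherwise $\bar N$ would contain a non-trivial word of length at most $4$. By Lemma~\ref{freeproduct}, $\bar H$ contains the free product $\bar G*\Z/\ell$, and hence a non-abelian free group. Such a subgroup lifts to $H$. Finally, the presentation of $H$ is finite if $V$ is finite, and $|H|=|V|$ if $V$ is infinite.
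\end{proof}

\subsection{Proof of Lemma \ref{cancellation}}\label{proofcancellation}

We recall small cancellation theory over a free product $F$ amalgamated along a common proper subgroup $C$ of the factors \cite[Chapter~V, \S11]{LS}. An element outside $C$ is a product $y_1\cdots y_q$ of elements of the factors, none of them in $C$, with adjacent terms in different factors. The number $q$ is its length. The element is \emph{weakly cyclically reduced} if $q=1$ or $y_qy_1\notin C$. A product $zz'$ is \emph{semi-reduced} if the last term of $z$ and the first term of $z'$ do not multiply into $C$, and \emph{reduced} if they lie in different factors.

A set $R$ of weakly cyclically reduced elements is \emph{symmetrised} if it contains all weakly cyclically reduced conjugates of its elements and of their inverses. An element $z$ is a \emph{piece} if two different elements of $R$ have semi-reduced factorisations $zz_1$ and $zz_2$. The condition $C'(\lambda)$ requires that $|r|>1/\lambda$ for all $r\in R$, and that $|z|<\lambda|r|$ whenever $r=zz_1$ is semi-reduced and $z$ is a piece.

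We use the following result \cite[Theorem~V.11.2]{LS}. \emph{Let $R$ be symmetrised and satisfy $C'(\lambda)$ with $\lambda\leq\frac16$. Then every non-trivial element of the normal closure of $R$ has a reduced factorisation $zsz'$, where some cyclically reduced $r\in R$ has a reduced factorisation $ss'$ and $|s|>(1-3\lambda)|r|$. In particular, the factors embed in the quotient.}

In our situation $C$ is normal in $F$, so lengths and (semi-)reduced products can be read off in $\bar F$. Let $R$ be the symmetrised set generated by the relators. The image in $\bar F$ of an element of $R$ is a cyclic permutation of some $\bar r^{\,\pm1}$, possibly with one letter split between its two ends. We claim that every piece has length at most $2m+1$.

Let $r_1=zz_1$ and $r_2=zz_2$ be semi-reduced factorisations of elements of $R$, with $|z|\geq2m+2$. Then $\bar r_1$ and $\bar r_2$ have the same first $2m+1$ letters. Apply Lemma~\ref{matching} to the last $2m$ of these, inverting both words if necessary. It shows that $r_1$ and $r_2$ are conjugates of the same $r^{\epsilon}$, and that this string has the same position in $\bar r^{\,\epsilon}$ for both. As their first letters agree too, $\bar r_1=\bar r_2$.

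It remains to lift this equality to $F$. Write $r_2=yr_1y^{-1}$, so that $\bar y$ centralises $\bar r_1$. In a free product, the centraliser of an element which is not conjugate into a factor is infinite cyclic. By Lemma~\ref{matching}, $\bar r_1$ is not a proper power. Hence $y\in\langle r_1\rangle C$. Since $T$ centralises $C$, the conjugation action of $F$ on $C$ factors through $\rho\colon F\to G$. Now $\rho$ sends every relator, and hence $r_1$, into the normal subgroup $D$, which centralises $C$. So $r_1$ commutes with $C$, and therefore with $y$. Thus $r_1=r_2$, which proves the claim.

All elements of $R$ have length at least $200m$, so $R$ satisfies $C'(\frac1{50})$. The quoted theorem shows that $G$ embeds in $H$. Applied to a lift in $N$ of a non-trivial element of $\bar N$, it gives the required string. This completes the proof of Lemma~\ref{cancellation}.

\section{Localisations of nilpotent groups}

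\emph{From now on, $p$ is a prime. We write $[g,x]=gxg^{-1}x^{-1}$, and $Z(G)$ for the centre of $G$.}
\medskip

We begin with the known positive result. We include its proof, so that both halves of our main theorem are established here.

\begin{proposition}[Dwyer--Farjoun; see \cite{Casacuberta,Libman}]\label{classtwo}
If $G\to H$ is a localisation and $G$ is nilpotent of class at most $2$, then so is $H$.
\end{proposition}

\begin{proof}
Replacing $G$ by its image, we may assume that $G\leq H$. Conjugation by an element of $Z(G)$ agrees with the identity on $G$, hence on $H$. So $Z(G)\leq Z(H)$.

Suppose that $g\in H$ satisfies $[g,G]\leq Z(H)$. Then $x\mapsto[g,x]$ is a homomorphism $G\to Z(H)$, and it extends to an endomorphism $\chi$ of $H$. Composing $\chi$ with an inner automorphism does not change it on $G$, so $\chi(H)\leq Z(H)$. Thus $h\mapsto\chi(h)h$ is an endomorphism of $H$. It agrees with conjugation by $g$ on $G$, hence on $H$, and so $[g,H]\leq Z(H)$.

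Applying this to the elements of $G$ gives $[G,H]\leq Z(H)$. We may then apply it to all elements of $H$, and we find that $[H,H]\leq Z(H)$.
\end{proof}

To use Theorem~\ref{criterion} in higher class, we need $p$-groups with few endomorphisms. Congruence subgroups have this property, because taking $p$-th powers identifies all layers of their natural filtration with one simple Lie algebra.

Let $c\geq2$. Put $(q,e)=(2,1)$ if $p$ is odd and $(q,e)=(3,2)$ if $p=2$, and let $n=e(c+1)$. For $e\leq j\leq n$, define
\[
G_j=\ker\bigl(\SL_q(\Z/p^n)\to\SL_q(\Z/p^j)\bigr),
\]
and put $G_j=1$ for $j>n$.

\begin{proposition}\label{congruence}
The group $G=G_e$ is a finite $p$-group of class $c$. Every non-injective endomorphism of $G$ has central image, and hence kills $[G,G]$.
\end{proposition}

\begin{proof}
The Lie algebra $\mathfrak s=\mathfrak{sl}_q(\mathbb F_p)$ is simple. For $e\leq j<n$, the assignment $1+p^jX\mapsto X$ identifies the layer $G_j/G_{j+1}$ with $\mathfrak s$. For $j,j'\geq e$, we have the standard congruences
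\begin{align*}
(1+p^jX)^p&\equiv1+p^{j+1}X &&\pmod{p^{j+2}},\\
[1+p^jX,\,1+p^{j'}Y]&\equiv1+p^{j+j'}(XY-YX)&&\pmod{p^{j+j'+1}}.
\end{align*}
So the $p$-th power map induces the identity of $\mathfrak s$ between consecutive layers, and the commutator induces the Lie bracket. It follows that $G_{j+1}$ is generated by the $p$-th powers of the elements of $G_j$. Since $[\mathfrak s,\mathfrak s]=\mathfrak s$, it also follows that $[G_j,G_{j'}]=G_{j+j'}$. In particular, the lower central series of $G$ is $G_e,G_{2e},G_{3e},\dots$, and $G$ has class $c$.

Let $\phi$ be an endomorphism of $G$. It commutes with $p$-th powers, so it preserves every $G_j$ and induces the same linear map $u\colon\mathfrak s\to\mathfrak s$ on every layer. It also preserves commutators, and $2e<n$, so $u$ is a Lie algebra homomorphism. By simplicity, $u$ is bijective or zero. In the first case, $\phi$ is an automorphism.

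In the second case, $\phi(G)\leq G_{e+1}$. Suppose that $\phi(G)\leq G_j$, where $e<j<n-e$. For $x\in G$ we have $x^{p^e}\in G_{2e}=[G,G]$, whence
\[
\phi(x)^{p^e}\in[G_j,G_j]=G_{2j}\leq G_{j+e+1}.
\]
As $j+e<n$, raising to the power $p^e$ is injective from $G_j/G_{j+1}$ to $G_{j+e}/G_{j+e+1}$. Hence $\phi(x)\in G_{j+1}$. By induction $\phi(G)\leq G_{n-e}$, and this subgroup is central.
\end{proof}

If $c\geq3$, then $[G,G]$ is not central, and so $G$ satisfies the hypothesis of Theorem~\ref{criterion}. That theorem also applies to some more familiar groups.

\begin{example}
The only non-injective endomorphism of a finite non-abelian simple group is the trivial one. So such a group has arbitrarily large localisations. This is known from \cite{GS}, where the localisations are moreover simple.
\end{example}

\begin{example}
Every non-injective endomorphism of the symmetric group $S_3$ kills the $3$-cycles. So this metabelian group of order $6$ has non-solvable localisations of every infinite cardinality.
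\end{example}

Theorem~\ref{criterion} and Propositions~\ref{classtwo} and~\ref{congruence} now give our main result.

\begin{theorem}\label{maintheorem}
For every prime $p$ and every $c\geq3$, there is a finite $p$-group $G$ of class $c$ with injective localisations $G\to H$ such that $H$ contains a non-abelian free group. The group $H$ may be chosen finitely presented, or of any prescribed infinite cardinality. In particular, the answer to both \textup{(F1)} and \textup{(F2)} is negative.

Consequently, every reflection of the category of groups sends all nilpotent groups of class at most $c$ to nilpotent groups if, and only if, $c\leq2$.
\end{theorem}

\begin{corollary}\label{central}
There are a reflector $I$ on the category of groups and a central extension $f$ of finite $p$-groups such that the kernel of $I(f)$ is not central.
\end{corollary}

\begin{proof}
Take $G\to H$ as in Theorem~\ref{maintheorem} with $c=3$, a reflector $I$ with this unit at $G$, and the quotient map $f\colon G\to G/Z(G)$. The codomain of $I(f)$ is nilpotent by Proposition~\ref{classtwo}, while its domain $H$ is not.
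\end{proof}

\begin{corollary}\label{spaces}
There are a map $f$ of spaces and a finite $p$-group $G$ such that the fundamental group of $L_fK(G,1)$ contains a non-abelian free group. In particular, homotopical localisations do not preserve nilpotent spaces.
\end{corollary}

\begin{proof}
For groups $A$ and $B$, the space of pointed maps $K(A,1)\to K(B,1)$ is weakly equivalent to the discrete set $\Hom(A,B)$. Let $f\colon K(G,1)\to K(H,1)$ be induced by a localisation from Theorem~\ref{maintheorem}. Then $K(H,1)$ is $f$-local. Since $f$ is an $f$-local equivalence, $L_fK(G,1)\simeq K(H,1)$.
\end{proof}

\begin{remark}\label{finalremark}
One can see exactly where the proof of Proposition~\ref{classtwo} stops working in class $3$. There $x\mapsto[g,x]$ is a crossed homomorphism $G\to[G,G]$, and it would have to be extended to $H$. In our example of class $3$, the normal closure of $T$ centralises $[G,G]$ and is generated by elements of order $\ell$. So every crossed homomorphism $H\to[G,G]$ vanishes on it. By (R3), this normal closure contains $[G,G]$, on which $x\mapsto[g,x]$ is non-trivial for suitable $g$. Hence no extension exists.

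The results of \cite{Aschbacher} are sometimes summarised by saying that class $3$ is preserved. Theorem~\ref{maintheorem} shows that this cannot hold for arbitrary targets. We have not been able to check the exact hypotheses in \cite{Aschbacher}, and nothing above depends on that paper. All our targets are infinite, and we do not decide whether a finite $p$-group can have a \emph{finite} non-nilpotent localisation. Nor do we decide whether nilpotency is preserved by every reflector that preserves surjections, which is the case of the Galois structures of \cite{Everaert} on groups with the surjections as extensions and without condition (B).
\end{remark}

\end{document}
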